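\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathpazo}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
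\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\Prob}{Prob}

\title[Physical measures for singular-hyperbolic attracting sets]
{Finiteness of attractors and physical measures, and statistical
stability, for singular-hyperbolic attracting sets in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider attracting sets of flows, possibly with equilibria, that have
a contracting bundle dominated by a volume expanding bundle of arbitrary
dimension. No sectional expansion, strong unstable direction or condition
on Lyapunov exponents is assumed. For a $C^1$ open and dense set of such
vector fields we prove that there are finitely many quasi-attractors. If
the field is $C^2$, each of them carries exactly one physical measure, a
hyperbolic SRB measure, and the basins of these measures cover almost all
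of the trapping region. For $C^1$ generic fields the physical measures
also exist, and they are statistically stable. The main tool is a random
perturbation at a very small scale, which allows us to modify the Lyapunov
exponents of all candidates for physical measures at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of the results}

A chaotic flow is best described by the frequencies with which its
trajectories visit the regions of phase space. The \emph{basin} of an
invariant probability $\mu$ of a flow $\phi_t$ is the set of points $x$
whose empirical measures $\frac1t\int_0^t\delta_{\phi_sx}\,ds$ converge to
$\mu$, and $\mu$ is \emph{physical} if its basin has positive volume.
Palis \cite{Pa} proposed that most systems have finitely many attractors,
carrying physical measures that describe almost every trajectory and
withstand perturbation. For uniformly hyperbolic systems this is the
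theory of Sinai, Ruelle and Bowen.

For Lorenz-like flows the theory rests on \emph{sectional hyperbolicity}:
the area of every plane in the center-unstable bundle is expanded.
Physical measures were constructed in \cite{APPV} in dimension three and
in \cite{LeY,CYZ} in higher dimensions. Araujo \cite{Ar} proved that a
sectional-hyperbolic attracting set of a H\"older-$C^1$ field has finitely
many of them, that their basins have full volume, and that they are
statistically stable.

Robustly chaotic flows need not be sectional-hyperbolic. The wild spiral
attractor of Turaev and Shilnikov \cite{TS}, and the robustly transitive
attractors of \cite{ABMR}, only expand the \emph{volume} of the
center-unstable bundle. Such sets are called \emph{singular-hyperbolic}
or \emph{pseudohyperbolic}. They may contain homoclinic tangencies, saddles
of different indices and measures with extra zero exponents. Their
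center-unstable disks may become thin under iteration, so the argument of
\cite{Ar} has no counterpart for them.

The general results available beyond sectional hyperbolicity are of two
kinds. Some assume non-uniform expansion, or another condition on the
exponents; see \cite{ABV,ASS} and the recent \cite{CM,COSY}. Others hold
for typical systems, but need a strong unstable bundle and a
one-dimensional center. These include Tsujii's theorem on physical
measures of surface endomorphisms \cite{Ts}, and the $C^1$ open and dense
finiteness of quasi-attractors due to Crovisier, Potrie and Sambarino
\cite{CPS}. Further finiteness results for diffeomorphisms, all away from
homoclinic tangencies, are announced in \cite{YY}.

Here we obtain finiteness of attractors and of physical measures for a
$C^1$ open and dense subset of \emph{all} singular-hyperbolic attracting
sets.

\subsection{Preliminary definitions}

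Let $M$ be a closed Riemannian manifold of dimension $d$, with volume
$\Leb$, and let $U\subset M$ be open with smooth boundary. If a $C^1$ field
$X$ points inward along $\partial U$, then $U$ is a \emph{trapping region},
with \emph{attracting set} $\Lambda_X=\bigcap_{t>0}\phi_t(U)$. This set is
\emph{singular-hyperbolic} if its equilibria are hyperbolic and there is a
continuous invariant splitting $T_{\Lambda_X}M=E^s\oplus E^{cu}$, with
$k=\dim E^{cu}\ge2$, such that for some $C,\lambda>0$ and all $t\ge0$
\[
\|D\phi_t|E^s_x\|,\qquad
\|D\phi_t|E^s_x\|\,\|D\phi_{-t}|E^{cu}_{\phi_tx}\|,\qquad
|\det D\phi_t|E^{cu}_x|^{-1}
\]
are all at most $Ce^{-\lambda t}$. These fields form a $C^1$ open set
$\cV(U)$.

A \emph{quasi-attractor} is a chain transitive compact invariant set with
a basis of trapping neighborhoods. Every transitive attracting set is one.
An invariant measure is \emph{SRB} if it has a positive exponent and its
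conditional measures on unstable manifolds are absolutely continuous.

\subsection{Statement of the results}

\begin{maintheorem}\label{A}
There is a $C^1$ open and dense set $\cO\subset\cV(U)$ such that every
$C^2$ field $X\in\cO$ has finitely many physical measures
$\mu_1,\dots,\mu_s$ in $U$. They are ergodic hyperbolic SRB measures, and
their basins cover Lebesgue almost every point of $U$.
\end{maintheorem}

\begin{maintheorem}\label{B}
Let $X$ belong to a suitable $C^1$ residual subset of $\cO$, or to a
suitable $C^3$ residual subset of the $C^3$ fields in $\cO$. Then $X$ has
finitely many physical measures in $U$, all ergodic and hyperbolic, and
their basins cover almost all of $U$. If $X_n\to X$ in the $C^1$ topology
and $\mu_n$ is a physical measure of $X_n$ in $U$, then every accumulation
point of $(\mu_n)$ is a convex combination of the physical measures of $X$.
\end{maintheorem}

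The topological counterpart needs no extra smoothness.

\begin{maintheorem}\label{C}
Every $X\in\cO$ has finitely many quasi-attractors in $U$, and their
number is locally constant on $\cO$. In Theorems~\ref{A} and~\ref{B}, each
physical measure is supported in a quasi-attractor and each
quasi-attractor supports exactly one. For $C^1$ generic $X$, the
quasi-attractors are homoclinic classes and equal the supports of the
physical measures.
\end{maintheorem}

In particular, open and densely, a smooth robustly transitive
singular-hyperbolic attractor has a unique physical measure, whose basin
has full volume. Unlike the results of \cite{Ar}, these statements cannot
hold for every field.

\begin{example}
Take the product of a suspended solenoid with a very slow flow on the
circle. The attracting set is singular-hyperbolic. If the circle flow has
infinitely many sinks, then the product has infinitely many attractors and
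physical measures. If the circle flow is trivial, then the product has no
physical measure.
\end{example}

Two of our perturbations are small only in the $C^1$ topology, so the
following is not proved here.

\begin{conjecture}
For every $r\ge2$, the conclusion of Theorem~\ref{A} holds on a $C^r$ open
and dense set of the $C^r$ fields in $\cV(U)$.
\end{conjecture}

We now describe the proof. Volume expansion forces many different pasts
to arrive at the same stable disk. Counting them defines a pressure, and a
compact set $\cG(X)$ of \emph{Gibbs states} which contains the limits of
almost all empirical measures. This is a version of Ruelle's folding
entropy \cite{Ru}, and its semicontinuity is analogous to that in
\cite{Ya}.

We want the Gibbs states to be hyperbolic. In the conservative setting,
Bochi and Viana \cite{BV} remove non-dominated gaps between exponents, and
Shub--Wilkinson \cite{SW} and Baraviera--Bonatti \cite{BB} remove zero
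exponents. We use their local perturbations. These work on most of the
volume of a small box, whereas the Gibbs states of the perturbed field are
unknown and could live on the remainder. The new ingredient,
Proposition~\ref{pr:random}, shows that if the boxes are placed at random,
then \emph{no} Gibbs state behaves in this way. Random perturbations at a
small scale were used before, for other purposes, by Moreira and Yoccoz
\cite{MY} and by Tsujii \cite{Ts}. As in \cite{Qi,CYZ}, the physical
measures of $C^1$ generic systems come from uniqueness of the candidates.

\subsection{Organization of the text}

Section~\ref{s:prel} collects what we need on the linear Poincar\'e flow
and on generic fields. Section~\ref{s:gibbs} introduces Gibbs states and
proves the estimate on random perturbations. Section~\ref{s:exp} applies it
to Lyapunov exponents. Theorems~\ref{A} and~\ref{C} are proved in
Section~\ref{s:finite}, and Theorem~\ref{B} in Section~\ref{s:stab}.

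\section{Preliminary results on singular-hyperbolic attracting sets}
\label{s:prel}

\subsection{Stable disks and the center-unstable Jacobian}

The theorems are local in $X$, so we work in a small ball
$\cV\subset\cV(U)$. We rescale time so that orbit segments of duration one
are almost straight. After replacing $U$ by a forward image and adapting
the metric, there are stable and center-unstable cone fields near $\ov U$
that express contraction and domination for all fields in $\cV$. The bundle
$E^s$ extends to an invariant bundle on $\ov U$, continuous in the point and
in the field, and tangent to stable disks $W^s_\delta(x)$; see \cite{AM}. We
fix a small $\delta>0$.

Let $J_t(x)$ be the Jacobian of $D\phi_t$ on $T_xM/E^s_x$. Reducing
$\lambda$, we have $J_t\ge C^{-1}e^{\lambda t}$ on $\ov U$ for all fields in
$\cV$. We say that $Y\in\cV$ is a \emph{$\zeta$-perturbation} of $X\in\cV$ if
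\[
\|Y-X\|_{C^0}<\zeta\quad\text{and}\quad
|\log J^Y_t-\log J^X_t|<\zeta\ \text{ on }\ov U,\ \text{ for }0\le t\le1.
\]
All fields sufficiently $C^1$ close to $X$ qualify, but $\zeta$ may be much
smaller than $\|Y-X\|_{C^1}$.

\subsection{The linear Poincar\'e flow}

The \emph{lift} of a regular point $x$ is the line $\RR X(x)$, viewed in
the projective bundle $\PP TM$. A measure is \emph{regular} if it gives no
mass to equilibria. Its \emph{lifted support} is the closure of the lifts
of the regular points of its support.

Over a line $L\not\subset E^s$, the derivative $D\phi_t$ induces a cocycle
$\psi_t$ on the $(k-1)$-dimensional space $N=T_xM/(E^s\oplus L)$. This is the
extended linear Poincar\'e flow of \cite{LGW}, modulo $E^s$. The lifts of
points of $\Lambda_X$ lie in $E^{cu}$, so $\psi_t$ is continuous near their
closure. For a regular invariant measure $\mu$ put
\[
\Lambda_i(\mu)=\inf_{t>0}\frac1t\int\log\|\wedge^i\psi_t\|\,d\mu,\qquad
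\lambda_i=\Lambda_i-\Lambda_{i-1}\qquad(1\le i\le k-1).
\]
The function $\Lambda_i$ is upper semicontinuous in the field and in the
regular measure. Volume expansion gives $\Lambda_{k-1}\ge\lambda$, and so
$\lambda_1>0$.

A compact invariant set $K$ of lines in $E^{cu}$ is \emph{$j$-dominated} if
over $K$ there is a dominated splitting $N=N^-_j\oplus N^+_j$ with
$\dim N^+_j=j$. By \cite{BG}, this holds if and only if the ratio of
singular values $\sigma_{j+1}(\psi_t)/\sigma_j(\psi_t)$ decays exponentially,
uniformly on $K$. Every such $K$ counts as $(k-1)$-dominated. In all cases
the full linear Poincar\'e flow, on $TM/L$, is then dominated at $j$ too. A
measure is $j$-dominated if its lifted support is.

From now on, an ergodic regular measure is called \emph{hyperbolic of index
$j$} if it is $j$-dominated and $\lambda_j>0>\lambda_{j+1}$. The second
inequality is void when $j=k-1$.

\subsection{Unstable disks and periodic orbits}\label{s:disks}

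We use Liao's estimates; see \cite[Section 2]{GY}. The time-one holonomy
is defined on the normal disk at $x$ whose radius is a small fixed multiple
of $|X(x)|$. After rescaling by $|X|$, these maps have uniformly
equicontinuous derivatives, and uniformly bounded second derivatives if $X$
is $C^2$. So the usual graph transform and distortion arguments apply to
them, however close the orbit comes to an equilibrium. The rescaled cocycle
$\psi^*_t=|X|\,|X\circ\phi_t|^{-1}\psi_t$ has the same exponents as $\psi_t$
for regular measures.

Let $K$ be $j$-dominated. For a large $T$, let $g$ be a continuous extension
to $\PP TM$ of $-\frac1T\log\|(\psi^*_T|N^+_j)^{-1}\|$. We evaluate $g$ at
regular points through their lifts. If $\lambda_j>0$ on a compact set of
regular measures carried by $K$, then by superadditivity we can choose $T$
and $\chi>0$ with $\int g>\chi$ on that set. For a small neighborhood $V$ of
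$K$ and for $Y$ near $X$, let $\Pl_Y(\chi,C)$ be the set of regular points
whose backward orbit lifts to $V$ and satisfies
\[
\int_{-t}^0g(\phi_sx)\,ds\ge\chi t-C\qquad\text{for all }t\ge0.
\]
Each $x\in\Pl_Y(\chi/2,1)$ has a $j$-dimensional unstable disk in its normal
section. The disk has radius proportional to $|Y(x)|$ and depends
continuously on $(Y,x)$ in the $C^1$ topology. Saturating these disks by
the flow gives $(j+1)$-dimensional manifolds $W_j(x)$ through almost every
point of any ergodic $j$-dominated measure with $\lambda_j>0$.

Such a measure is \emph{captured} by a hyperbolic periodic orbit $\gamma$ if
$W_j(x)$ has a transverse intersection with $W^s(\gamma)$ for almost every
$x$. A hyperbolic measure of index $j$ is \emph{related} to $\gamma$ if it is
captured by $\gamma$, and almost every stable manifold likewise meets
$W^u(\gamma)$ transversely. By Liao's shadowing lemma, every hyperbolic
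measure is related to some periodic orbit; see the proof of
\cite[Proposition 4]{LMM}.

\begin{lemma}\label{le:capture}
Let $K,g$ be as above. Let $\nu$ be an ergodic regular measure carried by
$K$ and captured by $\gamma$, with $\int g\,d\nu>\chi>0$. There are $\eps>0$
and a neighborhood $V$ of $K$ with the following property. Suppose that
$\|Y_l-X\|_{C^1}<\eps$, that $Y_l\to X$ in the $C^0$ topology, and that
$\mu_l$ are regular $Y_l$-invariant measures lifting to $V$. Suppose that
$\mu_l\to\mu$, where $\mu$ is regular, $\mu\ge c\nu$ for some $c>0$, and
almost every ergodic component of $\mu$ has $\int g>\chi$. Then, for large
$l$, a positive measure set of ergodic components of $\mu_l$ have
$\lambda_j>0$ and are captured by the continuation $\gamma_{Y_l}$.
\end{lemma}

\begin{proof}
Almost every backward $\nu$-orbit visits $\Pl_X(\chi,0)$ with positive
frequency. Hence some point in the support of $\nu|\Pl_X(\chi,0)$ has an
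unstable disk that meets $W^s(\gamma)$ transversely. Choose a ball $B$ around
it, $\eps$ and $V$ so that the same holds at all points of
$B\cap\Pl_Y(\chi/2,1)$ when $\|Y-X\|_{C^1}<\eps$. It suffices to show that
$\mu_l$ charges this set.

The points of $B$ with $\int_{-t}^0g>\chi t-\frac12$ for $0\le t\le t_1$
form an open set of $\mu$-measure greater than some $a>0$ independent of
$t_1$. On the other hand,
$\int(\chi-\frac1t\int_{-t}^0g)^+d\mu\to0$ as $t\to\infty$. Fix a large $t$
and apply the maximal ergodic inequality for $\mu_l$ to this integrand. We
obtain $C$ such that $\mu_l(\Pl_{Y_l}(\chi/2,C))>1-a/2$ for large $l$. Take
$t_1>2C/\chi$. For large $l$, a set of $x\in B$ of positive $\mu_l$-measure
satisfies $\int_{-t}^0g>\chi t-1$ for $t\le t_1$ and
$\phi_{-t_1}x\in\Pl_{Y_l}(\chi/2,C)$. These points lie in
$\Pl_{Y_l}(\chi/2,1)$.
\end{proof}

The same proof works for the reversed flow. Hence, if $\nu$ is hyperbolic
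and related to $\gamma$, then the same is true of every ergodic measure near
$\nu$, for a $C^1$ close field, whose lifted support is near a given
$j$-dominated set carrying $\nu$. The next lemma is the Hopf argument, as
in \cite{PS,RRTU}.

\begin{lemma}\label{le:hopf}
Let $Y$ be $C^2$, and let $\nu$ be a hyperbolic SRB measure related to
$\gamma$. Then $\supp\nu=\ov{W^u(\gamma)}$. If an ergodic measure $\mu$ is
captured by $\gamma$ and has absolutely continuous conditionals on the
corresponding manifolds $W_j$, then $\mu=\nu$.
\end{lemma}

\begin{proof}
By bounded distortion, absolutely continuous conditionals have positive
densities on whole leaves; see \cite{LY}. So a typical leaf lies in the
support, and almost all of its points lie in the basin. The inclination
lemma and the relation with $\gamma$ give the first claim.

The Pesin stable lamination of $\nu$ is absolutely continuous. So there is
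a disk in $W^u(\gamma)$ such that every $C^1$ close disk meets the basin of
$\nu$ in a set of positive measure. By the inclination lemma, an open part
of a typical leaf of $\mu$ is foliated by such disks. By Fubini's theorem
the two basins meet.
\end{proof}

\subsection{Generic vector fields}\label{s:generic}

We use the following properties of $C^1$ generic fields. The first two
follow from the connecting lemmas \cite{Ha,CMP,BC}; see \cite[Section 3]{GY}
for flows. The third follows from lower semicontinuity.
\begin{enumerate}
\item[(G1)] Every periodic orbit $\gamma$ is hyperbolic, and
$\ov{W^u(\gamma)}$ is Lyapunov stable. If this set is transitive, then it is
a quasi-attractor and is the homoclinic class of $\gamma$.
\item[(G2)] If $\gamma,\gamma'$ lie in one transitive set and
$\dim W^u(\gamma')\ge\dim W^u(\gamma)$, then $W^u(\gamma')$ has a transverse
intersection with $W^s(\gamma)$.
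\item[(G3)] The closure of the lift of $W^u(\gamma_Y)$ depends continuously
on $Y$ at $X$.
\end{enumerate}

Domination of $\psi_t$ is not automatically robust near equilibria. The
following variant of an argument of Li, Gan and Wen \cite{LGW} deals with
this.

\begin{lemma}\label{le:sing}
Let $X$ be generic and let $H=\ov{W^u(\gamma)}\subset U$ be a
quasi-attractor. Suppose that the closure $\wh H$ of its lift is
$j$-dominated. Then there is a $j$-dominated set $K\supset\wh H$ with the
following property. For every neighborhood $V$ of $K$ there is a trapping
neighborhood $U'$ of $H$ such that, for every $Y$ that is $C^1$ close to $X$
on $\ov{U'}$, each orbit in $U'$ either converges to an equilibrium or
eventually lifts to $V$.
\end{lemma}

\begin{proof}
Let $\sigma\in H$ be an equilibrium, and let $\alpha_1\ge\dots\ge\alpha_d$ be
the real parts of the eigenvalues of $DX(\sigma)$. Let $E_1$ be the spectral
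subspace of $\alpha_1>0$. Since $W^u(\sigma)\subset H$, the set $\wh H$
contains all lines in the unstable space of $\sigma$. Over lines in $E_1$
the exponents of the full linear Poincar\'e flow are
$\alpha_2,\dots,\alpha_d$, so $\alpha_{j+1}>\alpha_{j+2}$. Let
$T_\sigma M=G^+\oplus G^-$ be the corresponding splitting, with
$\dim G^+=j+1$.

We claim that $\wh H$ contains no line $L=\RR(e+f)$ with $0\ne e\in E_1$ and
$0\ne f\in G^-$. Such a line tends to $E_1$ in the future. The class of $f$
in $T_\sigma M/L$ grows at rate at most $\alpha_{j+2}$, so it lies in the
dominated bundle. In the past, $L$ tends to $G^-$. There the dominated bundle
has exponents at most $\alpha_{j+1}$, and domination forces
$\alpha_{j+1}<\alpha_1$. So the class of $e$ lies in the dominating bundle.
These two classes are opposite and nonzero, which is a contradiction.

It follows that $G^-$ is contracting. Let $W^{ss}$ be the strong stable
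manifold tangent to it. Suppose that $W^{ss}$ meets $H\setminus\{\sigma\}$.
By the connecting lemma, an arbitrarily small perturbation makes the field
linear near $\sigma$ and makes $W^u(\gamma)$ meet $W^{ss}$. Push the
connecting orbit slightly in a direction of $E_1$. It then passes
arbitrarily near $\sigma$ with direction $e+f$, where $|e|=|f|$. By (G3) this
contradicts the claim. So $W^{ss}\cap H=\{\sigma\}$.

Let $K$ be the union of $\wh H$ and the sets $\PP G^+$, over all
$\sigma\in H$. Each piece is $j$-dominated, and so is $K$. Consider the
limits of the lifts in the statement, as $U'$ shrinks to $H$, $Y\to X$ and
time tends to infinity. They form a compact invariant set, which agrees
with $\wh H$ over regular points. If it had a line over $\sigma$ outside
$G^+$, then by backward iteration it would have one in $G^-$. Follow the
approximating orbits backward. Their directions stay in a cone around $G^-$
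until they leave a fixed neighborhood of $\sigma$. The exit points accumulate
on $W^{ss}\cap H\setminus\{\sigma\}$, which is empty.
\end{proof}

\section{Gibbs states and random perturbations}\label{s:gibbs}

\subsection{Pressure along stable disks}

A finite set $S\subset\ov U$ is \emph{$t$-admissible} if it is
$(t,\delta)$-separated and $\phi_t(S)$ lies in one disk $W^s_\delta(y)$. For
a bounded function $F\ge0$ put
\[
[F]_t=\sup\Big\{\sum_{x\in S}\frac{F(x)}{J_t(x)}:\ S\text{ is
$t$-admissible}\Big\}.
\]
Two orbits that stay $10\delta$-close and end on a common stable disk also
start on a common stable disk, along which they approach each other. Hence
a tube of radius $5\delta$ contains a bounded number of orbits from an
admissible set.

Let $S$ be $(s+t)$-admissible. Pick $x\in S$ maximizing
$(F_2/J_t)(\phi_sx)$, remove the \emph{cluster} of points whose orbits stay
$\delta$-close to that of $x$ during $[s,s+t]$, and repeat. The time-$s$
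images of the chosen points form a $t$-admissible set. Each cluster is a
union of boundedly many $s$-admissible sets. Therefore
\begin{equation}\label{eq:sub}
[F_1\cdot F_2\circ\phi_s]_{s+t}\le C[F_1]_s[F_2]_t,
\end{equation}
with $C$ uniform on $\cV$. For continuous $h$, write
$h_t=\int_0^th\circ\phi_s\,ds$ and define
\[
P(X,h)=\lim_{t\to\infty}\tfrac1t\log[e^{h_t}]_t
=\inf_{t\ge1}\tfrac1t\log\big(C[e^{h_t}]_t\big).
\]
A \emph{Gibbs state} is an invariant probability $\mu$ on $\ov U$ with
$\int h\,d\mu\le P(X,h)$ for all continuous $h$. Gibbs states form a compact
convex set $\cG(X)$. Take $h=F/t$, average over the shifts in $[0,t)$, and
use convexity of the exponential and \eqref{eq:sub}. This gives
\begin{equation}\label{eq:block}
\int F\,d\mu\le\log\big(C[e^F]_t\big)\qquad
\text{for }\mu\in\cG(X),\ F\text{ continuous},\ t\ge1.
\end{equation}

\begin{lemma}\label{le:usc}
Given $X$, $h$ and $\eta>0$, there are $\zeta,C_\eta>0$ with the following
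property. Let $Y$ be a $\zeta$-perturbation of $X$. Let $S\subset\ov U$ be
$(t,\delta)$-separated for $Y$, with $\phi^Y_t(S)$ in a disk of radius
$\delta$ tangent to the stable cone. Then
\[
\sum_{x\in S}e^{h^Y_t(x)}/J^Y_t(x)\le C_\eta e^{t(P(X,h)+\eta)}.
\]
\end{lemma}

\begin{proof}
Fix a large $n$. Cut $[0,t]$ into blocks of length $n$ and form clusters
successively, starting from the end. Except during the last $T$ units of
time, each cluster lies on a disk whose images during time $T$ are small and
tangent to the stable cone. As $T\to\infty$ and $\zeta\to0$, such disks
converge uniformly to pieces of stable disks of $X$. The orbits and the
weights over time $n$ converge too. So for large $T$ and small $\zeta$ each
such block contributes a factor at most $C[e^{h_n}]^X_n$, with $C$
independent of $n$. For large $n$ this is at most $e^{n(P(X,h)+\eta)}$.
\end{proof}

\begin{lemma}\label{le:gibbs}
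\begin{enumerate}
\item If $Y_l$ are $\zeta_l$-perturbations of $X$ with $\zeta_l\to0$, then
$\limsup P(Y_l,h)\le P(X,h)$. Hence limits of Gibbs states of $Y_l$ are Gibbs
states of $X$.
\item For Lebesgue almost every $x\in U$, all limits of the empirical
measures of $x$ lie in $\cG(X)$. In particular $P(X,0)\ge0$.
\item If $P(X,0)=0$, then every Gibbs state is regular, and almost all its
ergodic components are Gibbs states.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma~\ref{le:usc}.

For (2), cover $\ov U$ by finitely many boxes, smoothly foliated by disks
$D$ tangent to the stable cone. Up to a bounded factor, $|\det D\phi_t|$ is
$J_t$ times the Jacobian along $\phi_{-t}D$. Hence
\[
\int_Ue^{h_t}\,d\Leb\le C\sup_D\int_{U\cap\phi_{-t}D}e^{h_t}/J_t
\le e^{t(P(X,h)+o(1))}.
\]
The second inequality comes from covering by $\delta$-disks and applying
Lemma~\ref{le:usc}. Now use the Borel--Cantelli lemma for a countable dense
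set of functions $h$.

For (3), normalize $h$ so that $P(X,h)=0$, and apply \eqref{eq:block} to
$F=\max(0,h_t)$. Since $e^F\le1+e^{h_t}$, we get $\int F\,d\mu=o(t)$. By the
ergodic theorem, $\int h\le0$ for almost every component. So almost every
component is a Gibbs state.

It remains to exclude the Dirac mass at an equilibrium $\sigma$. Take
$0\le F\le\lambda t/2$, with $F(\sigma)=\lambda t/2$, supported on points that
stay $\delta$-close to $\sigma$ during $[0,t]$. Then
$[e^F]_t\le[1]_t+Ce^{-\lambda t/2}\le e^{o(t)}$. So \eqref{eq:block} fails for
$\delta_\sigma$.
\end{proof}

\subsection{Random perturbations at a small scale}\label{s:random}

Let $X\in\cV$ be $C^3$, and let $r\to0$. Take a maximal $r$-separated set of
points $b\in\ov U$ outside the $\delta/2$-neighborhood of the equilibria. The
\emph{kick} at $b$ is the field $r^5\rho_bv_b$, written in a chart. Here
$\rho_b$ is a standard bump function, equal to $1$ on $B(b,3r)$ and supported
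in $B(b,4r)$. The vectors $v_b$ are independent and uniform in the unit ball
of $\RR^d$. The sum of all kicks is $C^3$ small.

We consider random fields
\[
Y_\omega=X+(\text{sum of the kicks})+\Xi_\omega,
\]
where $\Xi_\omega$ is either zero or a function of an independent Poisson
point process on $M$. We assume, for a fixed $m$, that:
\begin{enumerate}
\item[(R1)] $Y_\omega$ is a $\zeta$-perturbation of $X$, with $\zeta\to0$ as
$r\to0$; moreover $\|Y_\omega-X\|_{C^0}\le r^{1/2}$ and
$\|D^2Y_\omega\|\le r^{-3/2}$;
\item[(R2)] near any point $x$, the field $\Xi_\omega$ depends only on the
Poisson points within $r^{1/2}$ of $\phi^X_{[-m,m]}x$.
\end{enumerate}
Below, $\phi_t$ and $[\,\cdot\,]_t$ refer to $Y_\omega$.

Fix a partition of $M$ into cells of diameter at most $r$. The
\emph{territory} of an orbit segment $I$ is the union of the cells within
$r^{2/5}$ of $\phi^X_{[-m,m]}I$. The segment does not change if $\omega$ is
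modified outside its territory.

Put $L=c_1\log\frac1r$, where $c_1>0$ is so small that distances change by a
factor at most $r^{-1/10}$ in time $L$. For $\kappa\ge1$ put
$R=\kappa\log\frac1r$ and $t_*=R+2L$. A point $x$ is \emph{free} if
$d(\phi_tx,\phi_{t'}x)>r^{1/3}$ whenever $t,t'\in[-L/2,R+L]$ and $|t-t'|\ge1$.

Let $A_\omega$ and $A^+_\omega$ be random subsets of $\ov U$ such that:
\begin{itemize}
\item $A^+_\omega$ contains every point whose orbit stays $r^2$-close,
during $[0,R]$, to the orbit of a free point of $A_\omega$;
\item whether $x\in A^+_\omega$ does not change if $\omega$ is modified
outside the territory of $\phi_{[0,R]}x$.
\end{itemize}
Put $p=\int\Prob(x\in A^+_\omega)\,d\Leb(x)$ and $\Theta=P(X,0)$.

\begin{proposition}\label{pr:random}
There are $c_0,C_0>0$, independent of $\kappa$, such that for every
sufficiently small $r$ some $\omega$ satisfies
\[
[1_{A_\omega}\circ\phi_L]_{t_*}\le r^{c_0}e^{\Theta t_*}+r^{-C_0}p.
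\]
\end{proposition}

Thus a bound averaged over the point and the perturbation becomes a bound
on every stable disk.

\begin{proof}
Put $s=e^{-C_1t_*}$ and $T=C_2t_*$, and fix a net of mesh $e^{-C_3T}$ in
$\ov U$. The constants $C_1,C_2,C_3$ are large and chosen in this order. The
net has $r^{-O(\kappa)}$ points. Fix an integer $q$, independent of $r$, such
that this number is $o(r^{-q})$. Give each point $x$ the weight
$1/J_{t_*}(x)$.

\smallskip
\emph{Step 1: collisions have small weight.} We say that $x$ \emph{collides}
with $x'$ if $d(\phi_tx,\phi_{t'}x')\le r^{1/3}$ for some $t\in[L/2,t_*]$ and
$t'\in[L/2,t_*+T]$. A \emph{self-collision} is a collision with $x'=x$ and
$t'\ge t+1$. We claim that, for every $\omega$ and every $t_*$-admissible
$S$, each of the following subsets of $S$ has weight at most
$w_0=r^{\lambda c_1/3}e^{\Theta t_*}$:
\begin{enumerate}
\item[(a)] the points that collide with a given $x'$;
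\item[(b)] the points that have a self-collision;
\item[(c)] the points that stay $\delta$-close to an equilibrium during
$[t_*-L/2,t_*-2]$.
\end{enumerate}

Fix $t$ and $t'$ up to $\delta/(CL)$. There are $r^{-o(1)}$ choices. Divide
$S$ into clusters according to the orbits during $[t,t_*]$. Orbits in one
cluster also stay close after $t_*$, since they end on one stable disk.

In case (a), the orbit of $x$ follows a prescribed segment of the orbit of
$x'$ during $[t-L/2,t]$. In case (b), put $\tau=t'-t\ge1$. Then
$d(\phi_ux,\phi_{u+\tau}x)\le r^{1/5}$ for $u\in[t-L/2,t]$. Apply this at most
$L$ times, until the time exceeds $t$. We see that the orbit during
$[t-L/2,t]$ is determined, up to $5\delta$, by the cluster.

In both cases the interval $[t-L/2,t]$ contributes a factor at most
$Ce^{-\lambda L/2}$ in the proof of \eqref{eq:sub}. By Lemma~\ref{le:usc} and
(R1), the other two intervals together contribute at most
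$e^{(\Theta+o(1))t_*}$. Case (c) is the same as (a). This proves the claim.

\smallskip
\emph{Step 2: a moment estimate.} Let $y'$ be a point of the net, and let
$\mathbf b=(b_1,\dots,b_q)$ be distinct kick centers. Let $Y'$ be the field
$Y_\omega$ with these $q$ kicks removed. Let $\Gamma$ be the
$2s$-neighborhood of the stable disk $W^s_{3\delta}(y')$ of $Y'$. Then
$\Leb(\Gamma)\le Cs^k$. Let $\cT(y',\mathbf b)$ be the set of tuples
$(z_1,\dots,z_q)$ such that:
\begin{enumerate}
\item[(i)] For $Y'$, each $z_i$ lies in $A^+$. The territories of the
segments $\phi_{[0,R]}z_i$ are pairwise disjoint and avoid $\mathbf b$. The
orbit of $z_i$ passes within $2r$ of $b_i$ during $[R+L/2,R+L-2]$.
\item[(ii)] For $Y_\omega$, during $[0,R+L]$, the orbit of $z_i$ meets the
supports of the $q$ kicks only at that passage, and it ends in $\Gamma$.
\end{enumerate}

Fix the points $z_i$. The probability of (i) is at most
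$\prod_i\Prob(z_i\in A^+)$. Indeed, the event that $z_i\in A^+$ and that its
territory is a given set depends only on $\omega$ in that set. Such events
are independent when the sets are disjoint. Now sum over the territories.

Condition (i) and the set $\Gamma$ do not depend on $v_{b_1},\dots,v_{b_q}$.
Condition on all the other variables. The position of the $i$th orbit one
unit of time after its passage is a function of $v_{b_i}$. Its derivative is
close to $r^5\int\rho_{b_i}dt$ times a fixed matrix of bounded distortion,
and $\int\rho_{b_i}dt\ge r/C$. On the event (ii), the orbit then follows
$Y'$ for a time at most $L$. So (ii) has conditional probability at most
$(r^{-C}s^k)^q$.

Integrate over the $z_i$, and sum over the at most $(Cr^{-d})^q$ choices of
$\mathbf b$. Markov's inequality, with a loss of $r^{-q}$, and the choice of
$q$ give an $\omega$ such that
\begin{equation}\label{eq:moment}
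\Leb^q\Big(\bigcup_{\mathbf b}\cT(y',\mathbf b)\Big)\le(r^{-C}s^kp)^q
\qquad\text{for every $y'$ in the net.}
\end{equation}
The exponent $C$ is independent of $\kappa$ and $q$. We fix this $\omega$.

\smallskip
\emph{Step 3: a heavy admissible set contradicts \eqref{eq:moment}.} Let
$S\subset\phi_{-L}A_\omega$ be $t_*$-admissible. Pick $x_0\in S$, and let $y'$
be the point of the net nearest to $y=\phi_{t_*}x_0$. Discard the points of
types (b) and (c), and those that collide with $x_0$. Let $w$ be the
remaining weight. If $w\le2q^2w_0$ we are done, with $c_0=\lambda c_1/4$.
Otherwise, by Step 1, the tuples $(x_1,\dots,x_q)$ of remaining points
without mutual collisions have total product weight at least $w^q/2$.

We thicken each $x\in S$ to a set $B(x)$. Through the points
$z\in W^s_{r^3}(x)$ take parallel flat $k$-disks, tangent to the
center-unstable cone. In each disk keep the points whose time-$t_*$ image is
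within $s$ of $\phi_{t_*}z$, in the metric of the image disk. For large $C_1$,
(R1) shows that $\phi_{t_*}$ is almost linear on these pieces, and that the
orbits from $B(x)$ stay $r^2$-close to that of $x$. So the sets $B(x)$ are
disjoint. Also $J_{t_*}(z)=e^{o(t_*)}J_{t_*}(x)$, by (R1) and the continuity
of $J^X$. Fubini's theorem gives
\begin{equation}\label{eq:thick}
\Leb(\phi_LB(x))\ge r^Cs^k/J_{t_*}(x).
\end{equation}

Take a tuple without collisions. Since $x_i$ is not of type (c), its orbit
passes within $r$ of some center $b_i$ during $[t_*-L/2,t_*-2]$. We claim
that
\[
\prod_i\phi_LB(x_i)\subset\cT(y',\mathbf b).
\]
The absence of collisions gives every condition except the arrival in
$\Gamma$. To check it, let $z\in\phi_{t_*}W^s_{r^3}(x_i)$. The orbits of $z$
and $y$ avoid the $q$ kicks during $[0,T]$, so they are orbits of $Y'$. They
approach each other at the rate of the stable cone. The orbit of $y'$
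follows that of $y$ with negligible error.

Let $z'$ be a point on the $Y'$-stable disk of $y'$ such that the segment
from $z$ to $z'$ lies in the center-unstable cone. The segment joining
their orbits remains in this cone. Its length at time $T$ is bounded by a
constant times the stable contraction. By domination,
$d(z,z')\le Ce^{-cT}\le s$. This proves the claim.

Comparing \eqref{eq:thick} with \eqref{eq:moment}, we obtain
$\frac12(r^Cs^kw)^q\le(r^{-C}s^kp)^q$. Hence $w\le r^{-C_0}p$.
\end{proof}

\begin{corollary}\label{co:zero}
The set $\cR_0=\{X\in\cV:P(X,0)=0\}$ is a dense $G_\delta$. Its $C^3$
elements form a $C^3$ residual subset of the $C^3$ fields in $\cV$.
\end{corollary}

\begin{proof}
The function $P(\cdot,0)$ is nonnegative and upper semicontinuous. It
suffices to show that it vanishes at each continuity point $X$ of its
restriction to the $C^3$ fields. Suppose that $\Theta>0$. Take $\Xi=0$,
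$A=A^+=\ov U$ and $\kappa>(C_0+c_0+1)/\Theta$. Then
$[1]_{t_*}\le2r^{c_0}e^{\Theta t_*}$, so
\[
P(Y_\omega,0)\le\Theta-c_0/(\kappa+2c_1)+o(1).
\]
Since $Y_\omega\to X$ in the $C^3$ topology, this contradicts continuity.
\end{proof}

\begin{corollary}\label{co:rare}
Suppose that $\Theta=0$, that $A_\omega$ is open, and that
$p\le r^{-C}e^{-cR}$ with $C,c>0$ independent of $\kappa$. If $\kappa$ is
large, there are $\omega=\omega(r)$ such that
$\sup\{\mu(A_\omega):\mu\in\cG(Y_\omega)\}\to0$ as $r\to0$.
\end{corollary}

\begin{proof}
We get $[1_{A_\omega}\circ\phi_L]_{t_*}\le2r^{c_0}$, while
$[1]_{t_*}\le r^{-o(1)}$. Apply \eqref{eq:block} to continuous functions
increasing to $c_0\log\frac1r\cdot1_{A_\omega}\circ\phi_L$.
\end{proof}

Fix $n$. Let $\Phi_\omega$ be random continuous functions, uniformly bounded,
with oscillation $o(1)$ on balls of radius $r^2$. Suppose that
$\Phi_\omega(x)$ is determined by $\omega$ in the territory of
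$\phi_{[0,n]}x$. The \emph{fresh region} of $x$ is the
$3r^{2/5}$-neighborhood of $\phi^X_{[m+2,n+m]}x$.

We say that $\Phi$ has \emph{nonpositive mean} if the conditional expectation
of $\Phi_\omega(x)$, given everything except the Poisson points in the fresh
region, is at most $0$. We require this only at those $x$ for which points of
$\phi^X_{[-m,n+m]}x$ at time distance at least $1$ are more than
$\frac12r^{1/3}$ apart.

\begin{corollary}\label{co:avg}
If $\Theta=0$ and $\Phi$ has nonpositive mean, then there are
$\omega=\omega(r)$ such that $\int\Phi_\omega\,d\mu\le o(1)$, uniformly over
$\mu\in\cG(Y_\omega)$.
\end{corollary}

\begin{proof}
Fix $\beta>0$. Let $A_\omega$ be the set where the average of
$\Phi_\omega\circ\phi_{in}$ over $0\le i<\lfloor R/n\rfloor$ exceeds $2\beta$.
Reveal $\omega$ along the territory of an orbit, one block of length $n$ at a
time. Stop if the next fresh region meets what has been revealed, or if the
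separation condition above fails. Let $A^+_\omega$ be the set of points for
which the procedure does not stop and the average exceeds $\beta$.

The procedure does not stop for orbits close to a free orbit. So
$A^+_\omega$ has the required properties. The stopped sums form a
supermartingale with bounded increments, and Azuma's inequality gives
$p\le Ce^{-cR}$. By Corollary~\ref{co:rare} and invariance,
$\int\Phi_\omega\,d\mu\le2\beta+o(1)$. Finally, let $\beta\to0$ slowly.
\end{proof}

\subsection{Persistence and absolute continuity}\label{s:persist}

Suppose that $Y\mapsto\cF(Y)\subset\cG(Y)$ has closed graph over a Baire
space of fields in $\cR_0$. For compact $V\subset\PP TM$, let $\cF^V(Y)$ be
the set of measures in $\cF(Y)$ whose lifted support lies in $V$. For a
closed set $\cN$ of measures and $a\in\RR$, the set
\[
\{Y:\ \text{some }\mu\in\cF^V(Y)\cap\cN\text{ has }\Lambda_i(\mu)\ge a\}
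\]
is closed. Let $V$ and $\cN$ range over countable bases, and $a$ over the
rationals. A generic field is on the boundary of none of these sets. So,
for generic $X$, \emph{if $X$ belongs to one of them, then so does every
nearby field}. We call this property \emph{persistence}.

The family $\cG$ has closed graph. If a measure is close to an ergodic
measure $\mu$, then so are most of its ergodic components. Hence, for generic
$X$, an ergodic Gibbs state $\mu$ is approximated by ergodic Gibbs states of
any fields in $\cR_0$ converging to $X$, with lifted supports in shrinking
neighborhoods of that of $\mu$. This holds in both the $C^1$ and the $C^3$
topologies.

\begin{proposition}\label{pr:ac}
Let $X$ be $C^3$ generic in $\cV$. Every ergodic $j$-dominated Gibbs state
$\mu$ with $\lambda_j>0$ has absolutely continuous conditionals on the
manifolds $W_j$. In particular, hyperbolic Gibbs states are SRB.
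\end{proposition}

\begin{proof}
Take $g$ and $V$ as in Section~\ref{s:disks}, with $\int g\,d\mu>4\chi>0$. An
integer $n$ is a \emph{$\chi$-hyperbolic time} for $x$ if
$\int_{n-i}^ng(\phi_tx)\,dt>\chi i$ for $1\le i\le n$. By the Pliss lemma there
is $\theta>0$ such that an orbit segment on which the average of $g$ exceeds
$3\chi$ has a proportion at least $2\theta$ of $2\chi$-hyperbolic times.

Suppose that the conclusion fails. By ergodicity, the conditionals are
singular. So there is a compact set $K_0$ of regular points, with
$\mu(K_0)>1-\theta/10$, such that $\phi_{[-2,2]}K_0$ has zero volume in
$W_j(x)$ for every $x\in K_0$. Let $O$ be a small neighborhood of $K_0$.

Take $\Xi=0$. Let $A_\omega$ be the open set of points whose orbit lifts to
the interior of $V$ during $[0,R]$, and lies in $O$ at more than $\theta R$ of
its $2\chi$-hyperbolic times. Define $A^+_\omega$ in the same way, with
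$\chi$-hyperbolic times and slightly larger $V$ and $O$, and with the extra
condition $|X(x)|>r$. Free orbits stay $r^{1/3}/C$ away from the equilibria,
so lifts change little under displacements of size $r^2$. Hence this pair has
the required properties. By persistence and Lemma~\ref{le:gibbs}(1),
$Y_\omega$ has a Gibbs state close to $\mu$ whose regular part lifts to the
interior of $V$. For small $r$ this state gives $A_\omega$ mass at least
$1/2$. By Corollary~\ref{co:rare}, a contradiction follows once we prove
\begin{equation}\label{eq:ld}
\Leb(A^+_\omega)\le r^{-C}e^{-cR}.
\end{equation}

Cover $A^+_\omega$ by $r^{-C}$ boxes, foliated by $j$-disks $\Delta$ that are
transverse to the flow and tangent to the cone around $N^+_j$. At a
hyperbolic time $n$, a point $x\in\Delta$ has a neighborhood in $\Delta$, its
\emph{pre-disk}, which the holonomy maps with bounded distortion onto a disk
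of radius proportional to $|Y_\omega(\phi_nx)|$; see \cite{ABV}. That disk
contracts exponentially backward. So the holonomy times on it differ from
$n$ by less than $1$, and intersecting pre-disks of the same time lie in
bounded dilations of each other.

As $n\to\infty$, $r\to0$ and $O$ shrinks, the image disks centered in $O$
accumulate on sections of the manifolds $W_j(x)$ with $x\in K_0$. Hence,
given $\beta>0$, we can choose $O$ and an integer $\ell$ as follows. For
$n\ge\ell$, a fixed neighborhood $O'$ of $\phi_{[-1,1]}\ov O$ has relative
measure less than $\beta$ in these disks and in their dilations. Moreover, a
pre-disk of time at least $n+\ell$, whose center is in $O$ at time $n$, is
sent into $O'$ by the holonomy of time $n$.

Fix times $\ell\le n_1<\dots<n_a$ that are congruent modulo $\ell$. Consider
the points of $\Delta\cap A^+_\omega$ for which all these times are
hyperbolic and are spent in $O$. Let $\Delta_i$ be the union of their
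pre-disks of time $n_i$. Vitali's lemma and bounded distortion give
$\Leb_\Delta(\Delta_{i+1})\le C\beta\Leb_\Delta(\Delta_i)$, with $C$
independent of $\beta$ and $\ell$. Every point of $A^+_\omega$ has such a set
of times with $a\ge\theta R/\ell-1$. There are at most $\ell\,2^{R/\ell+1}$
such sets. Choosing $(C\beta)^\theta<1/4$ proves \eqref{eq:ld}.
\end{proof}

\section{Lyapunov exponents of Gibbs states}\label{s:exp}

We shall apply the same argument to three families of measures. Let
$\cW\subset\cV$ be open, and let $\cR\subset\cW\cap\cR_0$ be residual in $\cW$.
An assignment $\cR\ni Y\mapsto\cF(Y)\subset\cG(Y)$ is a \emph{stable family}
if the following hold.
\begin{enumerate}
\item[(F1)] Almost every ergodic component of a measure in $\cF(Y)$ lies in
$\cF(Y)$.
\item[(F2)] For each $X\in\cR$ there are $\eps>0$, numbers
$\zeta_l\downarrow0$, and compact sets $Z_l$ with open neighborhoods $O_l$,
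possibly empty, with the following property. Suppose that $Y_l\in\cR$ is a
$\zeta_l$-perturbation of $X$, with $C^1$ distance to $X$ less than $\eps$ on
$M$ and less than $\zeta_l$ on $Z_l$. If $\mu_l\in\cF(Y_l)$, then
$\mu_l(O_l)=0$, and all accumulation points of $(\mu_l)$ lie in $\cF(X)$.
\end{enumerate}
A stable family has closed graph, and each $\cF^V$ is again stable.

\begin{theorem}\label{th:family}
Let $\cF$ be a stable family which is nonempty on a non-meager set. Then
there are $X\in\cR$, a compact $V\subset\PP TM$ and $j$ such that every
ergodic measure in $\cF^V(X)$ is $j$-dominated with $\lambda_j>0$, and one of
them is hyperbolic of index $j$.
\end{theorem}

\begin{proof}
Shrink $\cR$ so that persistence holds. Among all $Y\in\cR$ and all ergodic
$\mu\in\cF(Y)$, choose a pair for which the set $D$ of dominated indices of
$\mu$ has the largest cardinality. Let $V$ be a small neighborhood of the
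lifted support of $\mu$. Shrink $\cW$ around $Y$ so that, on $\cR\cap\cW$, the
family $\cF^V$ is nonempty and every orbit lifting to $V$ is uniformly
dominated at the indices in $D$. By maximality, every ergodic measure of
$\cF^V$ is dominated at exactly these indices. In this setting we prove two
lemmas below.

\begin{lemma}\label{le:equal}
If $X\in\cR\cap\cW$, $\nu\in\cF^V(X)$ is ergodic and $i\notin D$, then
$\lambda_i(\nu)=\lambda_{i+1}(\nu)$.
\end{lemma}

\begin{lemma}\label{le:push}
Let $X\in\cR\cap\cW$ and let $j<j'$ lie in $D$. If $\Lambda_{j'}\ge\Lambda_j$
on $\cF^V(X)$, then there is $Y\in\cR\cap\cW$ with $\Lambda_{j'}>\Lambda_j$ on
$\cF^V(Y)$.
\end{lemma}

Let $j(Y)\ge1$ be the least number of positive exponents of an ergodic
measure in $\cF^V(Y)$. Choose $X\in\cR\cap\cW$ maximizing it, and put
$j=j(X)$. By Lemma~\ref{le:equal}, $j\in D$.

Suppose that no measure in $\cF^V(X)$ is hyperbolic of index $j$. Then
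$j<k-1$, and $\lambda_{j+1}\ge0$ on $\cF^V(X)$. Let $j'$ be the next element
of $D$. By Lemma~\ref{le:equal},
$\Lambda_{j'}-\Lambda_j=(j'-j)\lambda_{j+1}\ge0$. Lemma~\ref{le:push} gives
$Y$ with $\lambda_{j+1}>0$ on $\cF^V(Y)$. So $j(Y)>j$, a contradiction.
\end{proof}

\subsection{Local perturbations}\label{s:local}

Let $E\subset\RR^{d-1}$ be a subspace. Choose a subspace of codimension two
containing $E$, called the \emph{axis}, and a family of concentric homothetic
ellipses in the orthogonal plane. A \emph{twist} rotates the plane coordinate
along these ellipses. The angle depends on the ellipse and on the coordinate
along the axis. It vanishes outside a bounded cylinder, and is constant on a
\emph{core} occupying $90\%$ of the cylinder. A twist is the time-one map of a
divergence-free field. By lengthening the cylinder, we can make the
derivative of this field along the axis arbitrarily small. Translations and
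homotheties do not change the size of the derivative.

Let $B_0,\dots,B_{\ell-1}$ be linear isomorphisms of $\RR^{d-1}$, and let
$E_a$ be subspaces with $B_aE_a=E_{a+1}$. An \emph{$\eps$-pattern} is a
sequence $H_0,\dots,H_{\ell-1}$, where $H_a$ is a finite product of twists
for $E_a$. Their supports are disjoint and lie in the image of the open unit
ball under $B_{a-1}\cdots B_0$. Their generating fields have derivative
smaller than $\eps$. The next lemma is the construction of Bochi and Viana
\cite[Section 3]{BV}, in the form that we need.

\begin{lemma}\label{le:pattern}
Given $\eps>0$ and a bound for $\|B_a^{\pm1}\|$, there are $C,c>0$ with the
following property. Suppose that the map
$\bar B:\RR^{d-1}/E_0\to\RR^{d-1}/E_\ell$ induced by the product satisfies
\begin{equation}\label{eq:window}
\sigma_{i+1}(\bar B)>Ce^{-c\ell}\sigma_i(\bar B).
\end{equation}
Let $\Pi$ be an $i$-plane in its domain, and let $Q$ be a plane of
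codimension $i$ in its range. Then there is an $\eps$-pattern, with
arbitrarily long cylinders, such that on more than half of the unit ball the
derivative of $B_{\ell-1}H_{\ell-1}\cdots B_0H_0$ sends $E_0$ to $E_\ell$ and
sends $\Pi$ to a plane meeting $Q$ nontrivially.
\end{lemma}

\begin{proof}
We work modulo $E_a$. Let $\Pi_a$ be the images of $\Pi$, and $Q_a$ the
preimages of $Q$. Fix $\alpha>0$ so that round twists of angle $2\alpha$ have
size less than $\eps$. It is enough to construct the pattern on one cylinder,
because Vitali's theorem lets us almost fill the ball with small copies of
it. If $\Pi_a$ and $Q_a$ make an angle less than $\alpha$ for some $a<\ell$,
one twist suffices. So assume that all these angles are at least $\alpha$.

Choose $K_1$ large in terms of $\alpha$, and then $m_1$ much larger. Suppose
that on each block of $m_1$ steps the norm along $Q_a$ were at most half the
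conorm along $\Pi_a$. Then \eqref{eq:window} would fail, for suitable $C,c$.
So take a block where this does not happen.

Choose hyperplanes in $\Pi_a$ and $Q_a$ such that the expansions of the two
quotient lines over the block are that conorm and that norm. Use their sum,
and its images, as axes. In the two-dimensional quotient by the axis, $\Pi$
and $Q$ become lines spanned by unit vectors $v$ and $w$. The angle between
their images is bounded below in terms of $\alpha$. So is the ratio $|w|/|v|$
at the end of the block. It suffices to send the line of $v$ to that of $w$,
since the sum of the image of $\Pi$ and $Q$ is then a proper subspace.

Suppose first that the ratio grows by a factor $K_1$ between two times of
the block. At the first time, rotate $v$ by $\alpha/2$. At the second time
its image is within $\alpha$ of the line of $w$, and we rotate it onto that
line. The second twists are placed on small cylinders that almost fill the
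image of the first core.

Otherwise, all partial products on the quotient plane have distortion at
most $C(\alpha,K_1)$. Split a rotation taking $v$ to $w$ into $m_1$ equal
rotations, and conjugate them by the partial products. The resulting
elliptic twists have size at most $C(\alpha,K_1)/m_1<\eps$. In the quotient,
cores are sent to cores. Displacements along the axis are negligible when
the cylinders are long.
\end{proof}

We now place patterns at random. Let $X\in\cR\cap\cW$. Let $w\ge0$ be
continuous, with compact support consisting of regular points near
$\Lambda_X$. To each $c\in\supp w$ assign a pattern of length at most $m_0$.
The maps $B_a$ are the time-one maps of the full linear Poincar\'e flow along
the orbit of $c$, and $E_a$ is the projection of $E^s$ to the normal space.

Approximate $X$ by a $C^3$ field $X'\in\cR_0$. Take a Poisson process of
centers $c$ with intensity $w\,d\Leb/(|X'|\,v_r)$, where $v_r$ is the volume
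of a $(d-1)$-ball of radius $r$. The \emph{base} of $c$ is the normal disk of
radius $r$ at $c$. Its \emph{tube} is the $C(m_0)r$-neighborhood of the orbit
segment $\phi_{[0,m_0]}c$. Discard every tube that overlaps itself or another
tube. In each remaining tube, add the generator of $H_a$, scaled by $r$ and
multiplied by a bump function of time with integral one, in the flow box
between times $a$ and $a+1$. This defines $\Xi_\omega$, and we put
$Y_\omega=X'+(\text{kicks})+\Xi_\omega$.

The $C^1$ norm of $\Xi_\omega$ is at most $C\eps$ for small $r$, with $C$
depending only on $\cV$. By compactness, finitely many patterns suffice for
any prescribed accuracy. We let $r\to0$, while slowly improving the accuracy
and lengthening the cylinders. The axes contain the stable direction, which
we take for $X'$. So $D\phi^{Y_\omega}_t$, for $t\le1$, almost preserves this
stable bundle and has almost the same Jacobian on the quotient. By
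domination, the stable bundle of $Y_\omega$ converges to that of $X'$. Thus
(R1) and (R2) hold for $X'$, with $m=2m_0+2$.

Along an orbit segment as in Corollary~\ref{co:avg}, only $O(m)$ tubes are
determined by the conditioning. After them, in the limit $r\to0$:
\begin{itemize}
\item the times at which the orbit crosses bases form a Poisson process of
rate $w(\phi_tx)$, and the crossing points are independent and uniform;
\item a crossed tube is discarded with probability at most $C(m)\max w$;
\item across a retained tube, the derivative of the holonomy is that of the
pattern.
\end{itemize}

To comply with (F2), we cut $w$ off so that no tube comes near $Z_l$,
without changing it on orbits that avoid $O_l$. We multiply $\Phi$ by a
cutoff which vanishes on the affected orbit segments and equals $1$ on those
that avoid $O_l$. We choose $X'$ very close to $X$, then $r$ and $\omega$ by
Corollary~\ref{co:avg}, and then $Y_l\in\cR$ very close to $Y_\omega$. By
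Lemma~\ref{le:gibbs}(1) we obtain the following.
\begin{quote}
$(*)$ If the patterns are small enough and $\Phi$ has nonpositive mean, then
there are $Y_l\in\cR\cap\cW$ as in (F2) such that
$\limsup\int\Phi\,d\mu_l\le0$ for all choices of $\mu_l\in\cF^V(Y_l)$.
\end{quote}

Our functions $\Phi$ involve $\psi^Y_t$ for a fixed $t$. To make them depend
only on the territory, we compute $\psi^Y_t$ modulo the stable bundle of $X'$.
This changes it by $o(1)$. They also contain a continuous cutoff
$0\le\theta_0\le1$, supported on regular points near the supports of the
measures in $\cF^V(X)$. That family is compact and consists of regular
measures. So, once $t$ is fixed, we can make $\int(1-\theta_0)\,d\mu$ as small
as we please, uniformly on it.

\subsection{Gaps between exponents are dominated}

\begin{proof}[Proof of Lemma~\ref{le:equal}]
Suppose that $\Delta=\lambda_i(\nu)-\lambda_{i+1}(\nu)>0$, and put
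$\beta=10^{-7}\Delta$. For $e\in\{i-1,i,i+1\}$ let
$a_e=\frac1T\log\|\wedge^e\psi_T\|$, where $T$ is so large that
$\int a_e\,d\nu<\Lambda_e(\nu)+\beta$. By subadditivity,
\begin{equation}\label{eq:subadd}
\log\|\wedge^e\psi_t(x)\|\le\int_0^ta_e(\phi_sx)\,ds+C.
\end{equation}

There is a closed neighborhood $\cN$ of $\nu$ such that each $X$-invariant
$\mu\in\cN$ has $\int a_i\,d\mu<\Lambda_i(\nu)+\beta$ and, for all large $n$,
gives mass more than $3/4$ to the points where
\begin{equation}\label{eq:typ}
\Big|\frac1n\int_t^{t+n}a_e(\phi_sx)\,ds-\Lambda_e(\nu)\Big|<2\beta
\qquad\text{for all $e$ and all }t\in[0,4n].
\end{equation}
Indeed, fix $n_1$ such that the time-$n_1$ averages of $a_e$ are very close
to $\int a_e\,d\nu$ in $L^1(\nu)$. Require the same in $L^1(\mu)$, and use
Markov's inequality.

By persistence, every $Y\in\cR$ in some $C^1$ neighborhood of $X$ has a
measure in $\cF^V(Y)\cap\cN$ with $\Lambda_i\ge\Lambda_i(\nu)-\beta$. Fix a
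size for the patterns that keeps us in this neighborhood and is small
enough for $(*)$.

Let $\Omega$ be the open set of regular points at which $\psi_\ell$ satisfies
\eqref{eq:window} for some $\ell$. No ergodic measure of $\cF^V(X)$ is
$i$-dominated, so each of them charges $\Omega$. By (F1), almost every orbit
of every measure in $\cF^V(X)$ visits $\Omega$. By compactness, there are
finitely many times $t_a$ and continuous functions $\pi_a\ge0$, compactly
supported in $\phi_{-t_a}\Omega$, such that $\sum\pi_a\le1$ and
$\int\sum\pi_a\,d\mu>0.99$ on $\cF^V(X)$. For large $n$ put
\[
w=\frac1n\sum_a\pi_a\circ\phi_{-t_a},
\]
cut off outside a small neighborhood of $\Lambda_X$. On $\supp w$ we can take
$\ell\le m_0$, with $m_0$ independent of $n$. Also $\max w=O(1/n)$ and
$\int_0^{5n}w\circ\phi_t\,dt\le6$.

Call $x$ \emph{typical} if it satisfies \eqref{eq:typ} and
$\int_{2n}^{3n}w(\phi_tx)\,dt>1/2$. There is a continuous function
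$0\le\theta\le\theta_0$, supported on typical points, with
$\int\theta\,d\mu\ge1/2$ on $\cF^V(X)\cap\cN$.

For $c\in\supp w$ let $B^-=\psi_n(\phi_{-n}c)$ and $B^+=\psi_n(\phi_\ell c)$.
Let $\Pi$ be the image of the $i$ most expanded singular directions of $B^-$.
Let $Q$ be the span of the $k-1-i$ least expanded singular directions of
$B^+$. Assign to $c$ the pattern given by Lemma~\ref{le:pattern}.

Let $s_1^\pm\ge s_2^\pm$ be the two largest singular values of
$\wedge^iB^\pm$. Then $\wedge^iB^\pm$ differs from a map of rank one by a map
of norm $s_2^\pm$. If the derivative $G$ of the pattern satisfies
$G\Pi\cap Q\ne0$, then the product of the two rank one terms with $\wedge^iG$
vanishes. Hence
\[
\|\wedge^i(B^+GB^-)\|\le C(m_0)(s_1^+s_2^-+s_2^+s_1^-).
\]
Moreover
$(s_2^\pm)^2\le s_1^\pm s_2^\pm=\|\wedge^{i-1}B^\pm\|\,\|\wedge^{i+1}B^\pm\|$,
and $\Lambda_{i-1}+\Lambda_{i+1}=2\Lambda_i-\Delta$ at $\nu$. Suppose that
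$c=\phi_tx$, where $x$ is typical and $t\in[2n,3n]$. Then \eqref{eq:subadd}
and \eqref{eq:typ} give
\[
\log\|\wedge^i(B^+GB^-)\|\le n\big(2\Lambda_i(\nu)-\Delta/2+4\beta\big)+C.
\]
For large $n$, this improves on the bound \eqref{eq:subadd} by at least
$n\Delta/3$.

Let $x$ be typical. With conditional probability at least
$\frac14e^{-6}-o(1)>10^{-4}$, the orbit crosses exactly one fresh base, does
so during $[2n,3n]$, and enters a retained tube at a point where
$G\Pi\cap Q\ne0$. For any $x$, each tube adds at most a constant to
\eqref{eq:subadd}, and the expected number of tubes is bounded independently
of $n$. So, for some $C'$ independent of $n$, the function
\[
\Phi=\theta_0\Big(\log\|\wedge^i\psi^Y_{5n}\|
-\int_0^{5n}a_i\circ\phi^X_t\,dt-C'\Big)+10^{-4}\,\frac{n\Delta}3\,\theta
\]
has nonpositive mean.

Take $Y_l$ from $(*)$. Take $\mu_l\in\cF^V(Y_l)\cap\cN$ with
$\Lambda_i(\mu_l)\ge\Lambda_i(\nu)-\beta$. By (F2), the measures $\mu_l$
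accumulate on $\cF^V(X)\cap\cN$. We choose $n$, and then $\theta_0$, so that
$C'/5n$ and the error due to $1-\theta_0$ add up to less than $\beta$.
Dividing $(*)$ by $5n$, we obtain
\[
\limsup_l\Lambda_i(\mu_l)\le\Lambda_i(\nu)+2\beta-10^{-4}\Delta/30
<\Lambda_i(\nu)-\beta.
\]
This is a contradiction.
\end{proof}

\subsection{Removal of zero exponents}

\begin{proof}[Proof of Lemma~\ref{le:push}]
Extend the dominated bundles continuously from the maximal invariant set in
$V$. We use patterns of length one, made of round twists with a fixed small
angle, whose cylinders fill at least half of the ball. Modulo $E^s$, the
axis is the sum of a hyperplane of $N^+_j$ and a hyperplane of $N^-_j$
containing $N^-_{j'}$. The angle is so small that the invariant cones are
preserved. Let $w=\tau w_1$, where $0\le w_1\le1$ satisfies
$\int w_1\,d\mu\ge1/2$ on $\cF^V(X)$, and $\tau>0$ is small.

For $e=j,j'$, measure the volume on $e$-planes in the cone around $N^+_e$ by
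projecting along $N^-_e$. By domination, $\|\wedge^e\psi_n\|$ equals the
growth of this volume up to a uniform factor, both for $X$ and for its
perturbations. Under $\psi^X_t$ this growth does not depend on the plane. So
the perturbed growth is the unperturbed one, multiplied by one factor for
each tube.

For $e=j'$ the factor is $1+o(1)$, because the axis contains $N^-_{j'}$ and
twists preserve volume. For $e=j$, at the plane $N^+_j$, the factor is
$\partial H^1/\partial y^1+o(1)$. Here $(y^1,y^2)$ are coordinates on the
quotient by the axis, along $N^+_j$ and $N^-_j$. This derivative is positive
and is not constant. Its mean is $1$, because $H-\mathrm{id}$ has compact
support. By Jensen's inequality and compactness, its logarithm has mean at
most $-3a$, for some $a>0$.

The actual plane is close to $N^+_j$, unless another tube was crossed within
a bounded time before. That exception has probability $O(\tau)$, and so does
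the discarding of the tube. So, for small $\tau$, each fresh base contributes
at most $-2a$ to the mean logarithm. Hence, with $C'$ independent of $n$,
\[
\Phi=\theta_0\Big(\log\|\wedge^j\psi^Y_n\|-\log\|\wedge^j\psi^X_n\|
+a\int_0^nw\circ\phi^X_t\,dt-C'\Big)
\]
has nonpositive mean. Also
$|\log\|\wedge^{j'}\psi^Y_n\|-\log\|\wedge^{j'}\psi^X_n\||\le C'$ on the
support of $\theta_0$.

By domination, $\frac1n\int\log\|\wedge^e\psi_n\|$ is within $C/n$ of
$\Lambda_e$. Choose $n$, and then $\theta_0$, so that all the errors are
small compared with $a\tau$. Take $Y_l$ from $(*)$. Let
$\mu_l\in\cF^V(Y_l)$ converge along a subsequence to $\mu$. By (F2),
$\mu\in\cF^V(X)$. For large $l$ in the subsequence,
\[
\Lambda_j(\mu_l)\le\Lambda_j(\mu)-a\tau/3\qquad\text{and}\qquad
\Lambda_{j'}(\mu_l)\ge\Lambda_{j'}(\mu)-a\tau/6.
\]
Hence $\Lambda_{j'}>\Lambda_j$ on $\cF^V(Y_l)$ for large $l$.
\end{proof}

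\section{Finitely many physical measures for singular-hyperbolic attracting
sets}\label{s:finite}

The main theorems follow from this description of generic fields.

\begin{theorem}\label{th:generic}
For $C^1$ generic $X\in\cV$, the set $\cG(X)$ is the convex hull of finitely
many hyperbolic measures $\nu_1,\dots,\nu_s$. Each $\nu_i$ is related to a
periodic orbit $\gamma_i$. The sets $H_i=\supp\nu_i=\ov{W^u(\gamma_i)}$ are
pairwise disjoint quasi-attractors, and are homoclinic classes.
\end{theorem}

\subsection{Hyperbolic Gibbs states}

\begin{lemma}\label{le:absorb}
Let $X$ be generic, and let $\nu\in\cG(X)$ be hyperbolic and related to
$\gamma$.
\begin{enumerate}
\item The only ergodic Gibbs state captured by $\gamma$ is $\nu$.
\item The set $H=\supp\nu$ equals $\ov{W^u(\gamma)}$ and is a quasi-attractor.
\item The only hyperbolic Gibbs state on $H$ is $\nu$.
\end{enumerate}
\end{lemma}

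\begin{proof}
Let $\mu$ be an ergodic Gibbs state captured by $\gamma$. Take $C^3$ generic
fields $Y_l$ converging to $X$ in the $C^1$ topology. By persistence, they
have ergodic Gibbs states $\nu_l\to\nu$ and $\mu_l\to\mu$, whose lifted
supports lie in shrinking neighborhoods of those of $\nu$ and $\mu$. By
Lemma~\ref{le:capture}, for large $l$ the measure $\nu_l$ is hyperbolic and
related to $\gamma_{Y_l}$, and $\mu_l$ is captured by $\gamma_{Y_l}$.
Proposition~\ref{pr:ac} and Lemma~\ref{le:hopf} give $\mu_l=\nu_l$. This
proves (1).

They also give $W^u(\gamma_{Y_l})\subset\supp\nu_l$, and so
$W^u(\gamma)\subset H$. Conversely, $H\subset\ov{W^u(\gamma)}$, because
$W^u(\gamma)$ meets the stable manifolds of $\nu$-typical points. The set $H$
is transitive, so (G1) gives (2).

Let $\nu'$ be a hyperbolic Gibbs state on $H$, related to $\gamma'$. By (2),
$\gamma'\subset H$. By (G2) and the inclination lemma, one of $\nu,\nu'$ is
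captured by the periodic orbit of the other. So (3) follows from (1).
\end{proof}

\begin{lemma}\label{le:unique}
For generic $X$, each hyperbolic Gibbs state is the only Gibbs state in the
closure of some trapping neighborhood of its support.
\end{lemma}

\begin{proof}
Consider the pairs $(\cW,\gamma)$, where $\cW$ belongs to a countable basis
and $\gamma_Y$ is a continuation on $\cW$, such that a generic $Y\in\cW$ has a
hyperbolic Gibbs state $\nu_Y$ related to $\gamma_Y$. There are countably
many pairs. By persistence, they account for all hyperbolic Gibbs states of
generic fields. So we may fix one pair. Let $j$ be the index of $\nu_Y$, and
put $H_Y=\supp\nu_Y$.

Let $\cF_1(Y)$ be the set of Gibbs states supported in $H_Y$. This family is
stable, with $Z_l=\emptyset$. Indeed, for $Y_l$ as in (F2), any trapping
neighborhood of $H_X$ eventually traps $Y_l$ and contains $\gamma_{Y_l}$. It
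therefore contains $H_{Y_l}$.

Apply Theorem~\ref{th:family} to $\cF_1$ in any open subset of $\cW$. By
Lemma~\ref{le:absorb}(3), the hyperbolic measure that it provides is $\nu_X$.
So $V$ contains the lift of $H_X$, and $\cF_1^V(X)=\cF_1(X)$. Thus
$\lambda_j>0$ on $\cF_1(X)$ for a dense set of $X$. This is equivalent to a
uniform bound $\int g>\chi>0$, which persists for nearby generic fields by
(G3) and Lemma~\ref{le:gibbs}(1). So it holds on a residual subset of $\cW$.

On that subset, let $\cF_2(Y)$ be the set of measures in $\cF_1(Y)$ that are
singular with respect to $\nu_Y$. This family is stable too. Otherwise there
are $Y_l$ as in (F2) and $\mu_l\in\cF_2(Y_l)$ with a limit $\mu\ge c\nu_X$. We
take $\eps$ small enough for Lemmas~\ref{le:capture} and~\ref{le:sing}. Then
a positive measure set of components of $\mu_l$ is captured by
$\gamma_{Y_l}$. By Lemma~\ref{le:absorb}(1), these components equal
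$\nu_{Y_l}$, which is a contradiction.

The family $\cF_2$ contains no hyperbolic measure. By
Theorem~\ref{th:family}, it is empty for generic fields. So $\nu_X$ is the
only Gibbs state on $H_X$.

Finally, the ergodic Gibbs states in a small trapping neighborhood of $H_X$
are close to $\nu_X$, by compactness. By Lemmas~\ref{le:sing}
and~\ref{le:capture} they are captured by $\gamma_X$. Hence they equal
$\nu_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
Let $\cF_3(Y)$ be the set of Gibbs states for which almost no ergodic
component is hyperbolic. We check that this family is stable.

A generic $X$ has at most countably many hyperbolic Gibbs states
$\nu_1,\nu_2,\dots$, by Lemma~\ref{le:absorb}(1). Let $U_i$ be a trapping
neighborhood of $\supp\nu_i$ that is small enough for Lemmas~\ref{le:sing}
and~\ref{le:unique}. Put
\[
Z_l=\bigcup_{i\le l}\ov{U_i}\qquad\text{and}\qquad
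O_l=\bigcup_{i\le l}\phi_{-1}(U_i).
\]
Take $\zeta_l$ small, and let $Y_l$ be as in (F2). An ergodic Gibbs state of
$Y_l$ that charges $O_l$ is supported in some $U_i$ with $i\le l$. By
Lemma~\ref{le:gibbs}(1), it is close to $\nu_i$. Since $Y_l$ is $C^1$ close
to $X$ on $\ov{U_i}$, Lemma~\ref{le:sing} shows that it is hyperbolic. Hence
the measures in $\cF_3(Y_l)$ vanish on $O_l$. Their limits vanish on every
$U_i$, and so lie in $\cF_3(X)$.

By Theorem~\ref{th:family}, $\cF_3(X)$ is empty for generic $X$. So every
ergodic Gibbs state is one of the $\nu_i$. Suppose that there were infinitely
many. An accumulation point would be a Gibbs state, and so would charge some
$U_i$. Then infinitely many of the $\nu_l$ would be supported in $U_i$,
contrary to Lemma~\ref{le:unique}. The other claims follow from
Lemma~\ref{le:absorb} and (G1).
\end{proof}

\subsection{Finitely many quasi-attractors}

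For $X$ as in Theorem~\ref{th:generic}, fix small trapping neighborhoods
$U_i$ of $H_i$ with disjoint closures. By Lemma~\ref{le:gibbs}(1), the
following holds for all $Y$ in a small $C^1$ neighborhood of $X$:
\begin{quote}
$(**)$ Every Gibbs state of $Y$ charges $\bigcup_iU_i$. Every Gibbs state
supported in $\ov{U_i}$ is as close to $\nu_i$ as we wish.
\end{quote}
Let $\cO$ be the union of these neighborhoods, taken small enough for the
arguments below. It is open and dense. By Lemma~\ref{le:gibbs}(2), almost
every $Y$-orbit in $U$ enters some $U_i$, and all limits of its empirical
measures are then close to $\nu_i$. For $Y=X$ they equal $\nu_i$. So the
$\nu_i$ are the physical measures of $X$, and their basins cover almost all
of $U$.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $Q\subset U$ be a quasi-attractor of $Y$. Each of its trapping
neighborhoods carries a Gibbs state, by Lemma~\ref{le:gibbs}(2). By
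compactness, $Q$ carries a Gibbs state $\mu$. By $(**)$ and chain
transitivity, $Q$ lies in some $U_i$, and $\mu$ is close to $\nu_i$.

Apply Lemmas~\ref{le:sing} and~\ref{le:capture} to the regular part of $\mu$.
We find a point of $Q$ whose unstable disk meets $W^s(\gamma_{i,Y})$. A
quasi-attractor contains the unstable disks of its points. So
$\gamma_{i,Y}\subset Q$. Distinct quasi-attractors are disjoint, and every
trapping region contains one. Hence $Y$ has exactly $s$ quasi-attractors in
$U$, one in each $U_i$.

The claims about $C^1$ generic fields follow from Theorem~\ref{th:generic}.
For $C^2$ fields, we show next that the physical measures are
$\mu_1,\dots,\mu_s$, with $\supp\mu_i=\ov{W^u(\gamma_{i,Y})}$. This support
lies in the $i$th quasi-attractor.
\end{proof}

\subsection{Full volume of the ergodic basins}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $Y\in\cO$ be $C^2$, close to $X$ as above. By Lemma~\ref{le:hopf}, at
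most one hyperbolic SRB measure is related to $\gamma_{i,Y}$. So it suffices
to prove that every set $A\subset U_i$ of positive volume meets the basin of
such a measure. We follow the construction of Alves, Bonatti and Viana
\cite{ABV}. Let $j$ be the index of $\nu_i$. Take $K$ from
Lemma~\ref{le:sing}, and take $g,\chi,V$ as in the proof of
Proposition~\ref{pr:ac}.

Replace $A$ by a forward image and apply Fubini's theorem. We find a $j$-disk
$\Delta$, transverse to the flow and tangent to the cone around $N^+_j$, and
a compact set $A'\subset A\cap\Delta$ of positive measure. The forward orbits
from $A'$ lift to $V$, and their empirical measures accumulate near $\nu_i$.
Let $\eta$ be a limit of the time averages of normalized volume on $A'$. It
is invariant and close to $\nu_i$.

By the Pliss lemma, a proportion at least $\theta>0$ of the integer times are
hyperbolic and are spent in a fixed compact set of regular points. Here
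$\theta$ depends only on $X$. Let $\eta'\le\eta$ be a limit of the part of the
averages coming from the unit intervals that start at those times. Its mass
is at least $\theta$. By Vitali's lemma and bounded distortion, $\eta'$ is
bounded by a multiple of an average of volume measures on unstable disks,
saturated by the flow for unit time. Almost every point of $A'$ is a density
point for its pre-disks. So we may take these disks to be limits of disks in
which the orbit of $A'$ has relative measure tending to $1$.

If $Y$ is close enough to $X$, the ergodic components of $\eta$ that are not
close to $\nu_i$ have total mass less than $\theta/2$. The others are
hyperbolic and related to $\gamma_{i,Y}$, by Lemmas~\ref{le:sing}
and~\ref{le:capture}. So $\eta'$ charges components of the second kind. Almost
every component that it charges has non-singular unstable conditionals, and
is therefore SRB by ergodicity. By uniqueness, those of the second kind all
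equal one measure $\mu_i$.

One of the limit disks thus contains a set of positive measure of points
that lie in the basin of $\mu_i$ and in one Pesin block. By absolute
continuity, their stable manifolds meet all nearby disks in sets whose
measure is bounded away from zero. So they meet the orbit of $A'$. Hence $A$
meets the basin of $\mu_i$.
\end{proof}

\section{Statistical stability of singular-hyperbolic attracting sets}
\label{s:stab}

\begin{proof}[Proof of Theorem~\ref{B}]
We claim that, in both cases, $\cG(X)$ is the convex hull of the physical
measures of $X$, and that their basins cover almost all of $U$. For $C^1$
generic $X$ this was shown in Section~\ref{s:finite}.

Let $X\in\cO$ be $C^3$ generic. Theorem~\ref{A} gives the physical measures
and the covering property. By Lemma~\ref{le:gibbs}(2), these measures are
Gibbs states. By $(**)$ and Lemmas~\ref{le:sing} and~\ref{le:capture}, each
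ergodic Gibbs state of $X$ is hyperbolic and related to some $\gamma_{i,X}$.
It is SRB by Proposition~\ref{pr:ac}, so it equals $\mu_i$ by
Lemma~\ref{le:hopf}. Corollary~\ref{co:zero} and Lemma~\ref{le:gibbs}(3) now
give the claim.

Finally, let $X_n\to X$ in the $C^1$ topology. By Lemma~\ref{le:gibbs}(2),
every physical measure of $X_n$ in $U$ belongs to $\cG(X_n)$. By
Lemma~\ref{le:gibbs}(1), the accumulation points of such measures belong to
$\cG(X)$.
\end{proof}

\end{document}
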